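# Worst-Case Recourse of Low Out-Degree Orientations: Breaking the Logarithmic Barrier with a Deterministic Two-Part Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** An orientation with small out-degrees is a basic representation of a sparse graph that changes over time. For $n$-vertex graphs of arboricity at most $\alpha$, it has been known since 1999 that out-degree $O(\alpha)$ can be maintained with $O(\log n)$ edge flips per update. Recent work improves this bound on average. No smaller online bound valid at every update was known, even for fully dynamic forests. We give a deterministic online algorithm that maintains out-degree at most $27\alpha$ and makes
$$2^{O(\sqrt{\log\log n\,\cdot\,\log\log\log n})}=(\log n)^{o(1)}$$
flips at every insertion or deletion. A simpler version maintains out-degree $O(\alpha+\log n)$ with $O((\log\log n)^2)$ flips at every update. The method moves edges that cannot be absorbed quickly into a stash, keeps the dependencies among stash operations at logarithmic depth, and orients the stash by a local rule.

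## 1 Introduction

In dynamic edge orientation, a graph undergoes edge insertions and deletions, and its edges must be directed so that every out-degree stays small. If the arboricity is at most $\alpha$, each snapshot has an orientation of out-degree at most $\alpha$, but consecutive orientations may differ greatly. The number of edges reversed at an update is its *recourse*. Orientations support adjacency queries, matchings, colorings and forest decompositions, and every reversal must be passed on to these structures.

Much of the literature concerns amortized recourse. Brodal and Fagerberg (1999) [1] obtained out-degree $O(\alpha)$ with $O(\log n)$ amortized flips. Kowalik (2007) [2] and He et al. (2014) [3] reduced the flips by allowing larger out-degrees. Hiken and Wein (2026) [4] broke the logarithmic barrier with $O(\alpha\log\log n)$ amortized flips, and Dhulipala (2026) [5] removed the factor $\alpha$. Marques Domingues et al. (2026) [6] reached any fixed iterated logarithm. Superconstant lower bounds hold even offline [7].

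Amortized bounds allow individual updates to be expensive. How closely worst-case guarantees can approach them is a question going back to [1] and recalled in [6]. At out-degree $O(\alpha)$, reversing a shortest path to a vertex with spare capacity costs $O(\log n)$ flips [1]. To our knowledge, this has remained the best online worst-case bound for constant $\alpha$. Other methods relax the problem. For example, Kopelowitz et al. (2014) [8] and Berglin and Brodal (2020) [9] allow out-degree $O(\alpha+\log n)$. Bender et al. (2021) [10] obtain $O(\log\log n)$ flips with high probability, but for insertion-only forests and an update sequence fixed in advance. The sublogarithmic per-update bounds at out-degree $O(\alpha)$ in [6] require knowledge of future updates.

The difficulty is that an adversary who sees the orientation can keep inserting edges where capacity is scarcest. A short reversal path moves the excess load, but may leave it in another crowded place. Repeating this can produce a vertex whose nearest spare capacity is at logarithmic distance.

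To address this difficulty, we store the edges in two parts. The main part absorbs an edge whenever a short path allows it, and otherwise sends a nearby edge to a stash. After each update we undo a few of the most deeply nested stash operations. We prove that this keeps their dependency depth at $O(\log n)$. We then give a local algorithm that orients any stash of this depth with $(\log n)^{o(1)}$ flips per operation. Thus logarithmic worst-case recourse is not necessary at out-degree $O(\alpha)$, and neither is any fixed positive power of $\log n$.

Several ingredients have precedents. The growth of reachable sets and the comparison with an offline orientation come from [1]. Our aging potential and nested time windows adapt the analysis in [9]. Counting all edges alive during a window is also used in [4, 5]. Stashes are familiar from cuckoo hashing [11], and dispersing overloaded vertices is a theme of [10]. The only nonstandard result used without proof is the offline bound of [5].

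## 2 Methods

Let $V$ be a set of $n$ vertices. A simple graph on $V$ starts empty, and each update inserts or deletes one edge. A reinserted edge counts as a new edge. A *flip* is an edge present before and after an update whose direction has changed. Logarithms have base 2. We take $n$ larger than an absolute constant, since otherwise the orientation can be recomputed at every update.

### 2.1 Modeling

Given the arboricity bound $\alpha$, put
$$L=\lceil\log n\rceil,\qquad K=3L,\qquad \gamma=\lceil\alpha/K\rceil,$$
and let $R\ge0$ be an integer chosen later. The edges are partitioned into a *main part* and *stashes* $S_1,\dots,S_\gamma$.

In the main part, each vertex has at most $24\alpha$ out-edges, listed in order of arrival. A vertex with exactly $24\alpha$ is *full*. The $4\alpha$ earliest out-edges of a full vertex are *ripe*. The *ripe distance* from $v$ to $x$ is the length of a shortest directed path of ripe edges from $v$ to $x$.

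Adding an edge $xy$ to $S_i$ creates a *record* $o$ of that stash. Its *footprint* $F(o)$ is the set of vertices within undirected distance $R$ of $\{x,y\}$ in $S_i$ at that moment. Its *label* is
$$\ell(o)=1+\max\{\ell(o'):\ o'\text{ is an existing record of }S_i,\ F(o')\cap F(o)\ne\emptyset\},\tag{1}$$
where $\max\emptyset=0$. Footprints and labels never change. If an update deletes a stashed edge, the edge leaves $S_i$ but its record remains.

The *price* of an edge is the smallest label that it would currently receive, over the $\gamma$ stashes.

### 2.2 Placement and scheduling

Our schedule uses the following offline result.

**Fact 1** (Dhulipala [5, Proposition 3]). *There is a positive integer $f=f(n)=O(\log\log n)$ with the following property. Every sequence of $T$ updates to an initially empty simple $n$-vertex graph whose arboricity never exceeds $\alpha\in\{1,\dots,n\}$ admits orientations of out-degree at most $4\alpha$ with at most $fT$ flips in total.*

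These offline orientations appear only in the analysis. Set
$$M=(K+1)^R,\qquad h=\lceil\log(2^{12}KM^2)\rceil,\qquad r=3h,\qquad J=42(f+r).\tag{2}$$

The procedure $\mathrm{Place}(e,v)$ takes an edge $e$ that is currently in neither part, together with an endpoint $v$.

1. Suppose a vertex $x$ within ripe distance $r$ of $v$ is not full. Reverse a shortest ripe path from $v$ to $x$, and add $e$ to the main part, directed out of $v$.
2. Otherwise, among the ripe edges $x\to y$ whose tail is within ripe distance $r$ of $v$, choose one of minimum price. Reverse a shortest ripe path from $v$ to $x$, and add $e$ directed out of $v$. Move $xy$ to a stash attaining its price, and store $y$ in the new record as its *return vertex*.

Paths may have length zero. A reversed edge goes to the end of the list of its new tail. Both cases preserve the bound $24\alpha$.

To *pop* a record means to discard it and to remove its edge from the stash if that edge is still present.

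**Algorithm 1** (processing one update).

1. For an insertion of $e$, call $\mathrm{Place}(e,v)$ with either endpoint $v$. For a deletion, remove the edge from its part.
2. Perform $J$ *jobs*. In each job, pop a record of maximum label over all stashes, if there is one. If its edge was still present, call $\mathrm{Place}$ on that edge and its return vertex.

Algorithm 1 does not depend on how stashed edges are oriented. Section 2.4 supplies that orientation.

### 2.3 Theoretical properties

We use two conditions.

**Assumption 1.** An integer $\alpha\in\{1,\dots,n\}$ is given, and the graph always has arboricity at most $\alpha$.

**Assumption 2.** The radius $R$ is small enough that $4J<L-8$.

Assumption 1 is the standard input condition. It implies that every vertex set $X$ spans at most $\alpha|X|$ edges, and that every subgraph has an orientation of out-degree at most $\alpha$. Assumption 2 only restricts a parameter of the algorithm, and we verify it for both choices of $R$ used below.

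**Theorem 1.** *Under Assumptions 1 and 2, every label created by Algorithm 1 is less than $K$. Every stash has maximum degree less than $K$.*

**Theorem 2.** *Under Assumption 1, a deterministic online algorithm maintains out-degree at most $25\alpha+3\lceil\log n\rceil$ with $O((\log\log n)^2)$ flips at every update.*

**Theorem 3.** *Under Assumption 1, a deterministic online algorithm maintains out-degree at most $27\alpha$ with*
$$2^{O(\sqrt{\log\log n\,\cdot\,\log\log\log n})}$$
*flips at every update.*

Theorem 1 reduces arbitrarily long update sequences to local problems of logarithmic depth. Theorem 2 follows by taking $R=0$, and gives out-degree $O(\alpha)$ when $\alpha=\Omega(\log n)$. Theorem 3 is the main result and covers all arboricities. The implied constants are absolute, and both algorithms take polynomial time per update. Since they are deterministic, the bounds hold against an adaptive adversary. Complete proofs are in the Supporting Information.

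### 2.4 Computational algorithm

We now orient a single stash $S$. Put $\kappa=\lceil\log(K+1)\rceil$ and
$$q=\left\lceil\sqrt{\frac{\log K}{\log\log K}}\right\rceil,\qquad p=\lceil K^{1/q}\rceil,\qquad \rho_c=p\,2^q(8\kappa)^{q-c}\quad(0\le c\le q),\qquad R=8\rho_0.\tag{3}$$
Labels are grouped into blocks at $q+1$ scales. The block of label $k$ at scale $c$ is $\beta_c(k)=\lceil k/p^c\rceil$. Thus $\beta_0(k)=k$ and $\beta_q(k)=1$ for $1\le k\le K$.

Between operations, every edge of $S$ is *loose* or *packed*. A *cluster* is a connected component of the packed edges, possibly a single vertex. We maintain three invariants:

- each vertex has at most $2\alpha$ loose out-edges;
- each vertex has at most $\alpha$ packed out-edges;
- each cluster has fewer than $2^q$ vertices.

Let $\Gamma_c$ be the set of edges of $S$ with an endpoint in a cluster of size at least $2^c$. In particular, $\Gamma_0=S$.

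Each vertex $x$ carries *stamps* $s_0(x),\dots,s_q(x)$, initially zero. During an insertion with label $k$, a vertex $v$ is *$c$-fresh* if every $x$ within distance $4\rho_c$ of $v$ has $s_c(x)<\beta_c(k)$. Unless stated otherwise, distances are undirected distances in the current graph $S$.

An insertion of $uv$ with label $k$ follows rules (a)–(c). Ties are broken by a fixed order on the vertices.

**(a) Opening.** Unpack all edges of the clusters of $u$ and $v$. These edges remain in $S$ but become *pending*, that is, neither loose nor packed. Then add $uv$ to $S$ as a pending edge. This addition is an *event* with center $u$.

**(b) Settling.** Handle the pending edges one at a time. For a pending edge $e$, let $v_0$ be an endpoint. For $c=0,1,\dots,q-1$, let $D_c$ be the set of vertices reachable from $v_c$ by a directed path of at most $\rho_c$ loose edges. Apply the first available case.

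1. Some $z\in D_c$ has fewer than $2\alpha$ loose out-edges. Stop at $z$.
2. Some loose edge $z\to z'$ with $z\in D_c$ is not in $\Gamma_c$. Stop at $z$.
3. Otherwise, choose a $(c+1)$-fresh vertex $v_{c+1}\in D_c$ and continue.

Nothing is modified during this search. After stopping, reverse a shortest loose path from $v_0$ to $z$, and make $e$ a loose out-edge of $v_0$. In case 2, also pack $zz'$ and reorient the resulting cluster with out-degree at most $\alpha$. This packing is an *event* with center $z$.

**(c) Stamping.** Immediately after each event, for every $c\in\{0,\dots,q\}$, set $s_c(x)=\beta_c(k)$ for all $x$ within distance $2\rho_c$ of its center.

**(d) Deleting and undoing.** A deletion only removes its edge. Each record stores the previous values of everything its insertion overwrote. When the record is popped, we restore these stamps, and we restore the status and direction of the affected edges that are still present.

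Section B shows that a fresh vertex exists whenever case 3 is reached, and that the search stops by $c=q-1$.

### 2.5 Derived representations

Two standard constructions inherit the bound of Theorem 3.

**Adjacency labels.** Store at each vertex its name and the names of its out-neighbors. Two such labels determine adjacency, and each has $O(\alpha\log n)$ bits. Only $(\log n)^{o(1)}$ labels change at any update.

**Forest decomposition.** Number the out-edges of each vertex with distinct elements of $\{1,\dots,27\alpha\}$. Split each number class according to whether the tail precedes the head in a fixed vertex order. This gives $54\alpha$ forests; see [6, Section 1.3]. Only inserted or flipped edges need a new assignment.

## 3 Comparison

Table 1 compares online bounds that hold at every update. Here $\log^{(j)}$ is the $j$-fold iterated logarithm, for fixed $j\ge2$.

**Table 1.** Out-degree and worst-case recourse.

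| Method | Out-degree | Flips per update | Setting |
|---|---|---|---|
| Shortest-path repair [1] | $O(\alpha)$ | $O(\log n)$ | deterministic, fully dynamic |
| Berglin and Brodal [9] | $O(\alpha+\log n)$ | $O(\log n)$ | deterministic, fully dynamic |
| Marques Domingues et al. [6] | $O_j(\alpha+\log n)$ | $O_j(\min\{\alpha,\log n\}+\log^{(j)}n)$ | deterministic, fully dynamic |
| Bender et al. [10] | $3$ | $O(\log\log n)$ with high probability | insertion-only forests, oblivious adversary |
| Theorem 2 | $O(\alpha+\log n)$ | $O((\log\log n)^2)$ | deterministic, fully dynamic |
| Theorem 3 | $27\alpha$ | $(\log n)^{o(1)}$ | deterministic, fully dynamic |

Theorem 3 improves the first row, already for forests. Theorem 2 improves the third row when $\alpha$ grows faster than $(\log\log n)^2$. The comparison concerns recourse. The algorithms of [6, 9, 10] have much smaller running times than ours.

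## 4 Conclusion

We have shown that out-degree $O(\alpha)$ can be maintained deterministically with $(\log n)^{o(1)}$ flips at every update. This settles whether sublogarithmic worst-case recourse is possible at that out-degree.

Two questions remain. We do not determine the optimal recourse, and the known superconstant lower bounds do not match Theorem 3. The loss in our bound comes from the growth of the radii in (3). We also do not obtain sublogarithmic update time, since the algorithm examines large neighborhoods to select its few flips.

## Supporting Information

### A Proof of Theorem 1

By (1), two existing records of one stash whose footprints intersect have different labels. Every stashed edge has a record whose footprint contains its endpoints. Hence the maximum degree of a stash is at most the largest label, and the second assertion follows from the first. While all labels are at most $K$, a ball of radius $d$ in a stash has at most $(K+1)^d$ vertices.

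A *step* is an execution of line 1 of Algorithm 1, or a single job, possibly idle. A step creates at most one record and raises the largest label by at most one. Suppose that label $K$ occurs, and stop the execution after the first step that creates it.

For $1\le k\le K$, consider the last moment between steps at which no record has label at least $k$. Let the *window* $W_k$ consist of all subsequent steps, and put $w_k=|W_k|$. Then
$$W_K\subseteq\dots\subseteq W_1,\qquad w_k\ge K-k+1.\tag{4}$$

Fix $k$, and let $T$ be the number of update steps in $W_k$. Consecutive updates are separated by $J$ jobs, so
$$T\le w_k/J+1.\tag{5}$$

Call a job in $W_k$ *high* if it pops a record of label at least $k$ and also creates one of label at least $k$. The number of such records starts at zero and ends positive. It can increase only at an update or at the first step of the window, and then by at most one. Every other job pops such a record, so it decreases this number unless it is high. There are therefore at most $T$ of these decreasing jobs, and
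$$\text{at most }2T+1\text{ steps of }W_k\text{ are not high jobs.}\tag{6}$$

Call $U\subseteq V$ a *cover* if, for every high job in $W_k$, it contains all vertices within ripe distance $2h$ of the vertex at which $\mathrm{Place}$ starts.

**Lemma A.1.** *For every cover $U$,*
$$w_k\le96\alpha|U|+18(f+r)(T+1).$$

*Proof.* We first define a reference orientation during $W_k$. Give the edges present at its start a fixed orientation of out-degree at most $\alpha$. Orient the edges inserted during the window by Fact 1. The combined reference has out-degree at most $5\alpha$, changes only at updates, and makes at most $fT$ flips.

The *age* of a main edge is the number of edges that have arrived at its tail since it last arrived there. For a main edge, set
$$\varphi(e)=\begin{cases}1,&\text{if its direction differs from the reference},\\ 2\min\{1,\mathrm{age}(e)/(20\alpha)\},&\text{otherwise}.\end{cases}$$
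For a stashed edge, set $\varphi(e)=0$ if the reference directs it out of its return vertex, and $\varphi(e)=1$ otherwise.

Let $\Phi$ be the sum of $\varphi$ over main edges with tail in $U$ and over stashed edges whose records have label at least $k$. Always $\Phi\ge0$, and initially $\Phi\le48\alpha|U|$.

A ripe edge has age at least $20\alpha$. An arrival at a vertex raises the values of its other out-edges by at most $5\alpha\cdot2/(20\alpha)=1/2$ in total.

Consider a high job with reversed path $v_0,\dots,v_m$, where $m\le r=3h$. Let $e_0$ be the popped edge, let $e_i=v_{i-1}v_i$ for $1\le i\le m$, and let $e_{m+1}=v_mv_{m+1}$ be the edge sent to a stash. Thus $v_i$ gains $e_i$ and loses $e_{i+1}$ for $0\le i\le m$. Put $\delta_i=0$ if the reference directs $e_i$ out of $v_i$, and $\delta_i=1$ otherwise.

The edge $e_i$ has value $\delta_i$ on arrival. The ripe edge $e_{i+1}$ had value $1+\delta_{i+1}$ before the job. So if $v_i\in U$, its contribution to $\Phi$ changes by at most
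$$\delta_i-\delta_{i+1}-\tfrac12.$$
If $v_i\notin U$, its contribution changes by $0\le\delta_i-\delta_{i+1}+1$. The stash contribution changes by $\delta_{m+1}-\delta_0$. Summing over $0\le i\le m$, the $\delta$ terms cancel:
$$\Delta\Phi\le-\tfrac12\,\#\{i:v_i\in U\}+\#\{i:v_i\notin U\}.$$
If $m\le2h$, all path vertices lie in $U$. Otherwise at least $2h+1$ lie in $U$ and at most $h$ do not. In both cases $\Delta\Phi\le-1/2$.

A reference flip raises $\Phi$ by at most one. Apart from reference flips, any step that is not a high job raises it by at most $\frac32(r+1)+1\le4r$. By (6),
$$\tfrac12(w_k-2T-1)\le48\alpha|U|+fT+4r(2T+1),$$
which implies the claim. ∎

**Lemma A.2.** *For $k\ge2$, there is a cover $U$ with*
$$|U|\le\frac{8M^2w_{k-1}}{2^h\gamma}+\frac T\alpha.$$

*Proof.* At a given moment, let $Q_i$ be the set of vertices within distance $R$ in $S_i$ of the footprint of an existing record of $S_i$ with label at least $k-1$. All $Q_i$ are empty at the start of $W_{k-1}$. Deletions and pops cannot enlarge them. Adding $xy$ to $S_i$ adds to $Q_i$ only vertices within distance $2R$ of $\{x,y\}$, and there are at most $2M^2$ of these.

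Let $X_i$ be the union of $Q_i$ over $W_{k-1}$. Then $\sum_i|X_i|\le2M^2w_{k-1}$. Let $X$ consist of the vertices lying in at least $\gamma/2$ of the sets $X_i$, so that
$$|X|\le4M^2w_{k-1}/\gamma.$$
An edge of price at least $k$ has an endpoint in $Q_i$ for every $i$. Hence any edge having such a price during $W_k$ has an endpoint in $X$.

Let $G^*$ be the multigraph of all edges present at some moment of $W_k$. Every vertex set $Y$ spans at most $\alpha|Y|+T$ edges of $G^*$. Counting edges in $G^*$, define
$$U_0=X\cup\{v:\ v\text{ has at least }4\alpha\text{ edges to }X\},$$
$$U_{j+1}=\{v\in U_j:\ v\text{ has at least }4\alpha\text{ edges to }U_j\}.$$
From $4\alpha|U_0\setminus X|\le\alpha|U_0|+T$ we get $|U_0|\le2|X|+T/\alpha$. Counting degrees inside $U_j$ gives $4\alpha|U_{j+1}|\le2(\alpha|U_j|+T)$. By induction,
$$|U_j|\le2^{1-j}|X|+T/\alpha.$$

In a high job, every vertex within ripe distance $r$ of the start is full. Each of its ripe edges has price at least $k$, because the chosen edge had minimum price. Such a vertex either lies in $X$ or has $4\alpha$ edges to $X$, so it lies in $U_0$. By induction on $j$, every vertex within ripe distance $r-j$ lies in $U_j$. Since $r-h=2h$, the set $U=U_h$ is a cover of the stated size. ∎

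*Completion of the proof.* We have $\alpha/\gamma\le K$, $2^h\ge2^{12}KM^2$ and $r\ge36$. For $k\ge2$, the two lemmas and (5) give
$$w_k\le\frac{w_{k-1}}4+96T+18(f+r)(T+1)\le\frac{w_{k-1}}4+\frac J2(T+1)\le\frac{w_{k-1}}4+\frac{w_k}2+J.$$
Thus $w_k-4J\le(w_{k-1}-4J)/2$. For $k=1$, Lemma A.1 with $U=V$ similarly gives $w_1\le192\alpha n+2J$. Consequently
$$w_k\le4J+192n^2\,2^{1-k}.$$
Take $k=2L+9$, which is at most $K$ by Assumption 2. The last term is less than one, so $w_k\le4J$. But (4) gives $w_k\ge L-8>4J$, a contradiction. ∎

### B Correctness of the stash algorithm

We first consider sequences without pops. A sequence of insertions and deletions on an initially empty simple graph $S$ of arboricity at most $\alpha$ is *graded* if each insertion has a label in $\{1,\dots,K\}$ that exceeds the labels of all earlier insertions whose footprints meet its own. In a graded sequence, each vertex lies in at most $K$ footprints, and $S$ has maximum degree at most $K$.

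The following observations and Lemmas B.1 and B.2 apply up to the first failure of a search in rule (b). Lemma B.3 shows that no failure occurs.

**Invariants.** Path reversal preserves the bound on loose out-degrees. In case 2, the vertex $z$ gains one loose out-edge and loses $zz'$, which is not on the shortest path to $z$. Packing at stage $c$ involves clusters of size less than $2^c$, so the resulting cluster has size less than $2^{c+1}\le2^q$. Thus all three invariants hold. Since $S$ is simple, two clusters contain at most $(2^q-1)(2^q-2)$ edges. An insertion therefore has at most $4^q$ pending edges and at most $4^q$ events.

**Locality.** We have $2^q\le\rho_c$ and $\sum_{i\ge c}\rho_i\le2\rho_c$. During the insertion of $uv$, all sets $D_c$ and all event centers lie within distance $3\rho_0$ of $\{u,v\}$. Since $R=8\rho_0$, the footprint $F$ contains every vertex within distance $5\rho_0$ of any of them. In particular, the insertion reads and writes only stamps in $F$ and edges with both ends in $F$.

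**Stamps.** By locality and grading, stamps never decrease. During an insertion with label $k$,
$$s_c(x)\le\beta_c(k)\qquad\text{for all }x\in F\text{ and all }c.\tag{7}$$

Only events can enlarge $\Gamma_c$. The next lemma shows that enlargements near a given vertex belong to different blocks at scale $c$.

**Lemma B.1.** *Suppose an event in an insertion with label $k$ enlarges $\Gamma_c$, where $c<q$. Then there is a set $C$ of at most $2^q$ vertices, all within distance $\rho_c$ of the center, that meets every new edge of $\Gamma_c$. Every vertex within distance $\rho_c$ of $C$ has $s_c<\beta_c(k)$ before the event and $s_c=\beta_c(k)$ after stamping. Distances are measured after the event.*

*Proof.* When $uv$ is added, $u$ and $v$ are singleton clusters, so only $\Gamma_0$ grows. Take $C=\{u\}$. This is the first event of the insertion, so grading gives $s_0<k$ throughout $F$ beforehand. Rule (c) gives the assertion afterwards.

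A packing at stage $c'$ leaves $S$ unchanged and forms a cluster $C$ of size less than $2^{c'+1}$. It can therefore enlarge $\Gamma_c$ only for $1\le c\le c'$, and only by edges meeting $C$.

For such $c$, the search passed through a $c$-fresh vertex $v_c$. The center $z$ is within distance $2\rho_c$ of $v_c$, and all of $C$ is within distance $2^q\le\rho_c$ of $z$. A vertex within distance $\rho_c$ of $C$ is thus within $4\rho_c$ of $v_c$ and within $2\rho_c$ of $z$. Freshness gives the first stamp assertion, and rule (c) gives the second. ∎

**Lemma B.2.** *Fix $c\in\{0,\dots,q-1\}$ and an integer $a\ge1$. Let $Z$ be the set of vertices within distance $4\rho_{c+1}$ of a vertex with $s_{c+1}\ge a$. Let $\nu(x)$ count the vertices of $Z$ within distance $\rho_c$ of $x$ in the graph $(V,\Gamma_c)$. Put*
$$P=K4^q(K+1)^{6\rho_{c+1}},\qquad g=2^q(K+1)+2,\qquad j(x)=\max\{0,\ s_c(x)-(a-1)p\}.$$
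*Then $\nu(x)\le Pg^{j(x)}$ for every $x$ at all times between events, where an event includes its stamping.*

*Proof.* Deleting and unpacking cannot increase $\nu$. Split each event into two parts: first update $\Gamma_c$ while keeping the old set $Z$, and then update $Z$.

The second part adds to $Z$ only vertices within distance $6\rho_{c+1}$ of the center. Indeed, a new member is close to a newly stamped vertex, or reaches a previously stamped vertex through the new edge. So $\nu(x)$ rises by at most $(K+1)^{6\rho_{c+1}}$. It rises only if $x$ is within distance $\rho_c+6\rho_{c+1}$ of the center, which implies $x\in F$. The vertex $x$ lies in at most $K$ footprints, each with at most $4^q$ events. Hence all second parts together add at most $P$ to $\nu(x)$ over the entire sequence.

Since $j(x)$ never decreases and $\nu(x)$ starts at zero, it suffices to prove the following by induction over events. Whenever a first part enlarges the $\Gamma_c$-ball of radius $\rho_c$ about $x$, it leaves
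$$\nu(x)\le Pg^{j(x)}-P,\tag{8}$$
where $j(x)$ is evaluated after stamping.

Take $C$ from Lemma B.1. The vertex $x$ is within distance $\rho_c$ of $C$. Put $j'=\beta_c(k)-(a-1)p$.

Suppose $j'\le0$. Then $k\le(a-1)p^{c+1}$, so (7) gives $s_{c+1}<a$ throughout $F$. By locality, $F$ contains the ball of radius $\rho_c+4\rho_{c+1}$ about $x$. Hence $\nu(x)=0$, and (8) holds.

Suppose $j'\ge1$. Consider the part of a path after its last new edge. This shows that the new ball about $x$ lies in the union of the old balls about $x$ and about the endpoints of the new edges. These are at most $1+2^q(K+1)=g-1$ balls. By Lemma B.1, each of their centers had $j\le j'-1$ before the event, while $j(x)=j'$ afterwards. The induction hypothesis gives
$$\nu(x)\le(g-1)Pg^{j'-1}\le Pg^{j'}-P.\qquad∎$$

**Lemma B.3.** *On a graded sequence, every search succeeds and $S$ has out-degree at most $3\alpha$ between operations. An insertion writes the status or direction of at most $\Lambda=4^{q+1}\rho_0$ edges.*

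*Proof.* Suppose case 3 is reached at stage $c$. Every vertex of $D_c$ then has $2\alpha$ loose out-edges, all in $\Gamma_c$.

Let $D(i)$ be the set reachable from $v_c$ by at most $i$ loose edges. For $i<\rho_c$, the loose out-edges of $D(i)$ lie inside $D(i+1)$. Thus $2\alpha|D(i)|\le\alpha|D(i+1)|$, and
$$|D_c|\ge2^{\rho_c}.$$

Apply Lemma B.2 with $a=\beta_{c+1}(k)$. Then $Z$ is exactly the set of vertices that are not $(c+1)$-fresh. The set $D_c$ lies within $\Gamma_c$-distance $\rho_c$ of $v_c$. Also $j(v_c)\le p$, by (7) and $\beta_c(k)\le ap$. Hence $|D_c\cap Z|\le Pg^p$.

Since $\rho_{c+1}\ge p2^q\ge p(q+1)$, $p\ge2$ and $\kappa\ge2$,
$$\log(Pg^p)\le(\kappa+2q)+6\kappa\rho_{c+1}+p(q+\kappa+1)<8\kappa\rho_{c+1}=\rho_c.$$
So $D_c$ contains a $(c+1)$-fresh vertex.

For $c=q-1$ this conclusion is impossible. Every vertex of $D_{q-1}$ has an incident edge, and received the stamp $s_q=1=\beta_q(k)$ when that edge was added. It is therefore not $q$-fresh. Hence case 3 is never reached at stage $q-1$, and the search stops.

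The out-degree bound follows from the invariants. Settling one pending edge writes that edge, at most $2\rho_0$ path edges, and fewer than $4^q$ cluster edges. The total is at most $4^q(1+2\rho_0+4^q)\le\Lambda$. ∎

It remains to allow pops. The *history* of a stash is the chronological list of the insertions belonging to its existing records, together with the deletions of their edges.

**Lemma B.4.** *Under Assumptions 1 and 2, the history is always graded, and its footprints are the recorded ones. The state of the stash equals the result of running Section 2.4 on its history.*

*Proof.* Each graph in the history is a subgraph of the input graph at the corresponding time. It is therefore simple and has arboricity at most $\alpha$. We use induction on stash operations. The assertion is preserved by deletions, and by insertions because of (1) and Theorem 1.

Suppose a record $o$ is popped. It has maximum label, so every later insertion $o'$ in the history satisfies $F(o')\cap F(o)=\emptyset$.

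Compare the runs on the history with and without $o$, also omitting the deletion of its edge if there was one. Immediately after $o$, the two states differ only in stamps in $F(o)$ and in edges with both ends in $F(o)$. A later insertion $o'$ has the same footprint in both runs, because that footprint contains neither endpoint of the omitted edge. By locality, it reads and writes the same data in both runs, and none of those data lie inside $F(o)$. The remaining deletions remove the same edges in both runs.

Thus the shortened history is graded and has the recorded footprints. Its final state is obtained by removing the edge of $o$ and restoring the surviving data that $o$ overwrote. This is rule (d). ∎

### C Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Take $R=0$, and let each stashed edge keep the direction it had when it left the main part. Then $M=1$ and $r,J=O(\log\log n)$, so Assumption 2 holds for large $n$. By Theorem 1, the out-degree is at most
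$$24\alpha+\gamma K\le25\alpha+K.$$
Each of the $J+1$ steps of an update changes the direction of at most $r+1$ edges. The recourse is therefore $O((\log\log n)^2)$. ∎

*Proof of Theorem 3.* If $\alpha\ge K$, Theorem 2 gives out-degree at most $26\alpha$ with a smaller recourse bound.

Suppose $\alpha<K$, so that $\gamma=1$, and use the parameters (3). Then
$$\log R=O\!\left(\frac{\log K}{q}+q\log\log K\right)=O\!\left(\sqrt{\log K\,\log\log K}\right).$$
By (2), $r,J=O(R\log K)=K^{o(1)}$, so Assumption 2 holds for large $n$.

Theorem 1 and Lemmas B.3 and B.4 show that the stash has out-degree at most $3\alpha$ between operations. With the main part, the total is at most $27\alpha$.

A step contains at most one undo, one path reversal in the main part, and one stash insertion. An undo restores only edges written by the corresponding insertion. The number of flips at any update is therefore at most
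$$(J+1)(r+2+2\Lambda)=R^{O(1)}=2^{O(\sqrt{\log\log n\,\cdot\,\log\log\log n})}.$$

Finally, in both algorithms at most $\gamma Kn$ records exist at any time. Each step consists of graph searches, restoration of stored values, and static orientations of clusters. Each update thus takes polynomial time. ∎
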